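# Small deviations of multiplicative chaos and the non-universal exponents of short-range critical wetting

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the two-dimensional lattice Gaussian free field above a hard wall in the potential $be^{-2\gamma\varphi}-ae^{-\gamma\varphi}$, the standard effective model for short-range wetting in three dimensions. Brézin, Halperin and Leibler predicted in 1983 that its critical exponents vary continuously with $\omega=\gamma^2/2$ for $0<\omega<2$. We prove this in the whole range. We determine up to constant factors the free energy and the length at which height fluctuations saturate, including logarithmic corrections, and we determine the mean height up to a bounded error.

We also show that the free energy has an essential singularity at $\omega=2$, and that beyond this value the critical point moves away from zero quadratically in $\omega-2$. The proofs carry the small deviations approach of [BOW24] over to a difference of two chaos measures, which may be critical or supercritical.

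## 1 Introduction

### 1.1 Critical wetting with short-range forces

A liquid film on a flat wall is commonly described by its local thickness $\ell\ge0$ and the Hamiltonian
$$\int\Big(\tfrac{\Sigma}{2}|\nabla \ell|^2+Be^{-2\kappa \ell}-Ae^{-\kappa \ell}\Big)\,d^2x .$$
As $A$ decreases to a critical value $A_c$, the film thickens and a lateral correlation length diverges like $(A-A_c)^{-\nu}$. Mean-field theory gives $\nu=1$. The renormalisation group calculations of Brézin, Halperin and Leibler [BHL83], see also [LKZ83, FH85], predict instead that $\nu$ depends on the wetting parameter $\omega=k_BT\kappa^2/(4\pi\Sigma)$:
$$\nu(\omega)=\begin{cases}(1-\omega)^{-1},&0<\omega\le \frac12,\\ (\sqrt2-\sqrt\omega)^{-2},&\frac12\le\omega<2.\end{cases}\tag{1.1}$$
The free energy should vanish with exponent $2\nu$. The critical point should be $A_c=0$ for $\omega\le2$, and positive for $\omega>2$.

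These predictions are supported by simulations of the interface model [GK88]. Their relevance to the three-dimensional Ising model has been debated since [BLK86], see [SRP22] for a recent contribution. This article concerns the interface model.

### 1.2 Rigorous results on wetting

For the two-dimensional lattice free field, entropic repulsion by a hard wall was quantified in [BDG01] and recently to second order in [FLW26]. The existence of a wetting transition for contact potentials was proved in [CV00], and pathwise estimates appear in [Vel07]. Critical behaviour has been determined for pinning without a wall [BV01], for free fields in dimension at least three [GL18], and for the low-temperature solid-on-solid model [Lac18].

The closest rigorous work on the exponential potential is that of Lemberger [Lem95]. He obtained exponential decay at the mean-field rate in a perturbative regime of small $\omega$. To our knowledge, (1.1) has not been established for any $\omega>0$.

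### 1.3 Small deviations and exponential interactions

Barashkov, Oikarinen and Wong [BOW24], building on [LRV22], studied the Gaussian multiplicative chaos of a planar field with zero spatial mean. They showed that for $\gamma<2$ its mass is below $\varepsilon$ with probability $\exp(-\Theta(\varepsilon^{-4/\gamma^2}))$, and deduced the order of the Sinh–Gordon free energy. Their mechanism is that a small mass is best achieved by damping all Fourier modes beyond some length scale, at a constant cost per cell of that size. The free energy is then the inverse area of a cell. For related and later progress on convex exponential interactions, see [HZ24, ABHZ26, ABBD26].

We use the same mechanism for wetting, where two new difficulties appear. First, the potential is a non-convex difference of exponentials. We must therefore exclude configurations in which one chaos is large while the other is small. Second, the repulsive chaos is critical at $\omega=\frac12$ and supercritical beyond. We handle both by comparing the field with a one-dimensional equation of Fisher–KPP type. This comparison replaces the iteration over scales in [BOW24].

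### 1.4 Main results

Let $\mathbb T_N=(\mathbb Z/N\mathbb Z)^2$ with $N$ even, and let $\Delta\varphi(x)=\sum_{y\sim x}(\varphi_y-\varphi_x)$. Let $X$ be the Gaussian field with zero spatial mean and covariance $2\pi(-\Delta)^{-1}$. The massless free field is the infinite measure $\mathfrak m$ given by
$$\int F\,d\mathfrak m=\int_{\mathbb R}\mathbb E[F(\zeta+X)]\,d\zeta .$$
It is proportional to $\exp(\frac1{4\pi}(\varphi,\Delta\varphi))\,d\varphi$.

Fix $b>0$ and $0<\gamma<\beta$. For $a\ge0$ set
$$V_a(y)=be^{-\beta y}-ae^{-\gamma y}\quad(y\ge0),\qquad V_a(y)=+\infty\quad(y<0).$$
The model of Section 1.1 is the case $\beta=2\gamma$, with $\gamma\varphi=\kappa\ell$ and $\omega=\gamma^2/2$. For a bulk field $h>0$ let
$$Z_N(a,h)=\int\exp\Big(-\sum_{x}\big(V_a(\varphi_x)+h\varphi_x\big)\Big)\,d\mathfrak m,$$
and write $\langle\cdot\rangle$ for the corresponding Gibbs expectation. The free energy at coexistence and the critical point are
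$$f(a)=\lim_{h\downarrow0}\limsup_{N\to\infty}\frac{\log Z_N(a,h)}{N^2},\qquad a_c=\sup\{a\ge0:f(a)=0\}.$$
All our bounds hold equally with $\liminf$ in place of $\limsup$.

For $\alpha>0$ put $q(\alpha)=\frac2\alpha+\frac\alpha2$ and
$$m_\alpha(t)=\begin{cases}q(\alpha)\,t,&\alpha<2,\\ 2t-\frac14\log(1+t),&\alpha=2,\\ 2t-\frac34\log(1+t),&\alpha>2.\end{cases}$$
If $\gamma<2$, then $m_\gamma-m_\beta$ has derivative at least $q(\gamma)-q(\beta\wedge2)>0$. For $a\in(0,1)$ we can thus define a length $\xi=\xi(a)$ by
$$a\,e^{\gamma(m_\gamma(\log\xi)-m_\beta(\log \xi))}=1.\tag{1.2}$$
We begin with the free energy.

**Theorem 1.1.** *Let $\gamma<2$. Then $a_c=0$ and*
$$f(a)\asymp\xi(a)^{-2}\qquad\text{as }a\downarrow0 .$$
*In particular, for $\beta=2\gamma$ and with $\nu=\nu(\omega)$ as in (1.1),*
$$f(a)^{-1/2}\asymp\xi(a)\asymp\begin{cases}a^{-\nu},&0<\omega<\frac12,\\ \big(a\,|\log a|^{1/4}\big)^{-\nu},&\omega=\frac12,\\ \big(a\,|\log a|^{3\sqrt{\omega/8}}\big)^{-\nu},&\frac12<\omega<2.\end{cases}$$

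The next theorem gives the thickness of the film and identifies $\xi$ as its lateral length scale.

**Theorem 1.2.** *Let $\gamma<2$. There are $c,C>0$ such that for all small $a$, all $0<h\le c\,\xi^{-2}/\log\xi$ and all $N\ge N_0(a,h)$,*
$$\big|\langle\varphi_0\rangle-m_\beta(\log\xi)\big|\le C,\qquad \max_{x\in\mathbb T_N}\Big|\langle\varphi_0\varphi_x\rangle-\langle\varphi_0\rangle^2-\log_+\frac{\xi}{1+|x|}\Big|\le C .$$

**Remark 1.3.** Up to a bounded error, the covariance is that of a free field of mass $1/\xi$. This property determines $\xi$ up to a constant factor, and it is the sense in which $\xi$ is a correlation length here. For $\beta=2\gamma$, the thickness $\gamma\langle\varphi_0\rangle$ is asymptotic to $(1+2\omega)\log\xi$ when $\omega\le\frac12$, and to $\sqrt{8\omega}\log\xi$ when $\frac12\le\omega<2$, as predicted.

The last theorem describes how the range of power laws ends.

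**Theorem 1.4.** *Let $(\gamma,\beta)$ range over a compact subset of $\{2\le\gamma<\beta\}$. There are $c,C>0$ such that*
$$c(\gamma-2)^2\le a_c\le C(\gamma-2)^2,$$
*and for all small $a>0$ with $a\ge C(\gamma-2)^2$,*
$$e^{-C/a}\le f(a)\le e^{-c/a}.$$
*In particular, at $\omega=2$ we have $a_c=0$ and $-\log f(a)\asymp1/a$.*

**Remark 1.5.** The linearised renormalisation group of [FH85] replaces the wall by a finite step and evolves it linearly. This amounts to using $m_2$ in place of $m_\beta$ when $\beta>2$. It gives the logarithmic power $\sqrt{\omega/8}$, and a critical point that is linear in $\omega-2$. Theorems 1.1 and 1.4 confirm the exponent (1.1) and correct both of these finer predictions.

### 1.5 Outlook

We do not prove exponential decay of correlations at distances much larger than $\xi$. For $\omega>2$ we locate the transition but do not treat the singularity at $a_c$. It would also be interesting to show that $\xi^2f(a)$ converges, and to construct the field seen at scale $\xi$.

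## 2 A comparison principle for the lattice free field

### 2.1 Preliminaries

#### 2.1.1 Notations

Constants $c,C>0$ may depend on $b$ and on the exponents. They never depend on $a$, $h$, $N$ or the scale parameter $T\ge1$. We always take $N$ large after all other parameters have been fixed.

We write $\bar\varphi$ for the spatial mean, $|x|$ for the distance to $0$ in $\mathbb T_N$, and
$$S_\alpha(\varphi)=\sum_xe^{-\alpha\varphi_x}.$$
The eigenvalues of $-\Delta$ are $\lambda(k)=4-2\cos k_1-2\cos k_2\asymp|k|^2$, where $k\in\frac{2\pi}N\mathbb Z^2\cap(-\pi,\pi]^2$.

#### 2.1.2 Decomposition of the field

Let $p_s=e^{s\Delta}(0,0)$ and define $s=s(t)$ by $2\pi\int_0^sp_r\,dr=t$. Let $X_t$ be the centred Gaussian field with covariance
$$\Gamma_t=2\pi\int_0^{s(t)}e^{r\Delta}\,dr .$$
The quantity $p_s$ is at least its analogue on $\mathbb Z^2$, and converges to it as $N\to\infty$. That analogue equals $(4\pi s)^{-1}+O(s^{-2})$ for large $s$. Hence $1/p_s\le C(1+s)\le Ce^{2t}$, and $s(T)\asymp e^{2T}$ for large $N$. Since $\dot\Gamma_t=e^{s\Delta}/p_s$, there is an absolute constant $K$ such that
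$$\dot\Gamma_t(x,x)=1,\qquad 0\le\dot\Gamma_t\le Ke^{2t}\quad\text{as quadratic forms}.\tag{2.1}$$

The increments of $X_T$ have smaller variance than those of $X$. The asymptotics of the potential kernel of $\mathbb Z^2$ therefore give
$$\Gamma_T(x,y)\ge T-\log(1+|x-y|)-C\qquad\text{for }|x-y|\le2e^T.\tag{2.2}$$

Let $g_0$ be an independent centred Gaussian variable of variance $2\pi s(T)/N^2$. Comparing Fourier modes shows that $X+g_0$ has the law of $X_T+Y$, where $Y$ is an independent Gaussian field with $\bar Y=0$. For large $N$ we have $\mathbb P(|g_0|\le1)\ge\frac12$. Thus, for $F\ge0$ and $j\in\mathbb Z$,
$$\int F\,\mathbf 1_{\{j\le\bar\varphi\le j+1\}}\,d\mathfrak m\le2\int_{j-1}^{j+2}\mathbb E F(\zeta+g_0+X)\,d\zeta\le6\sup_{j-1\le\bar w\le j+2}\mathbb EF(w+X_T),\tag{2.3}$$
where the supremum is over deterministic fields $w$. Summing over $j\ge0$ gives, when $hN^2\ge1$,
$$\int F\,e^{-h\sum_x\varphi_x}\mathbf 1_{\{\bar\varphi\ge0\}}\,d\mathfrak m\le12\sup_w\mathbb EF(w+X_T).\tag{2.4}$$

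#### 2.1.3 Reflection positivity

The Gibbs measure has a ferromagnetic nearest-neighbour interaction. It is therefore reflection positive for lines bisecting edges, whatever the single-site measure. We use two classical consequences [FSS76, FILS78]. Gaussian domination states that
$$\langle e^{(u,\varphi)}\rangle\le\mathbb Ee^{(u,X)}\qquad\text{if }\bar u=0.\tag{2.5}$$
The chessboard estimate implies, for $B\subset\mathbb T_N$ and bounded $F\ge0$, that
$$\Big\langle\prod_{x\in B}F(\varphi_x)\Big\rangle\le\Big\langle\prod_{x\in\mathbb T_N}F(\varphi_x)\Big\rangle^{|B|/N^2}.\tag{2.6}$$

### 2.2 Comparison with a one-dimensional equation

We call $U\in C^1([0,T]\times\mathbb R)$ a *subsolution* if, off a smooth curve $y=m(t)$, the derivative $U_{yy}$ is continuous, is bounded on bounded sets, and
$$U_t\le\tfrac12U_{yy}+2U-\tfrac12U_y^2 .\tag{2.7}$$
With equality, this is the local potential approximation of the Polchinski equation; see [BBD24] for background. Because of (2.1), it gives a rigorous one-sided bound for the lattice field.

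**Proposition 2.1.** *If $U$ is a subsolution, then for every $w\in\mathbb R^{\mathbb T_N}$,*
$$\mathbb E\exp\Big(-\frac1K\sum_xU\big(0,w_x+X_T(x)\big)\Big)\le\exp\Big(-\frac{e^{-2T}}K\sum_xU(T,w_x)\Big).$$

*Proof.* Let $(M_r)_{r\le T}$ be the continuous Gaussian martingale with $M_0=w$ and bracket $\dot\Gamma_{T-r}\,dr$. Then $M_T$ has the law of $w+X_T$, and each coordinate of $M$ is a Brownian motion. In particular, Itô's formula applies to $U(T-r,M_r(x))$, by mollification.

Put $W=K^{-1}e^{-2t}U$ and $F_r=\exp(-\sum_xW(T-r,M_r(x)))$. By (2.1), with $t=T-r$, the drift of $F_r$ divided by $F_r$ is
$$\sum_x\big(W_t-\tfrac12W_{yy}\big)+\tfrac12\big(W_y,\dot\Gamma_tW_y\big)\le\frac{e^{-2t}}K\sum_x\big(U_t-2U-\tfrac12U_{yy}+\tfrac12U_y^2\big)\le0 .$$
So $F$ is a non-negative local supermartingale, and $\mathbb EF_T\le F_0$. ∎

### 2.3 Construction of subsolutions

Let $\mathcal L=\partial_t-\frac12\partial_y^2-2$. Suppose that $p<1$ satisfies the Fisher–KPP inequality $\mathcal Lp+2p^2\le0$. Then $U=-\log(1-p)$ satisfies (2.7), because
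$$U_t-\tfrac12U_{yy}+\tfrac12U_y^2-2U=\frac{p_t-\frac12p_{yy}}{1-p}+2\log(1-p)\le2p+2\log(1-p)\le0.\tag{2.8}$$
Note that $p$ may be negative.

The link between exponential sums and Fisher–KPP fronts goes back to [DS88, CLD01]. The use of heat equation solutions in a logarithmically shifted frame follows [HNRR13]. The first lemma builds the front generated by the repulsion. Throughout, $z=y-m(t)$.

**Lemma 2.2.** *Let $\beta>0$. There are smooth functions $m$ and $\rho$ on $[0,\infty)$, with $m(0)=-1$ and $0<m'\le q(\beta\wedge2)$, such that for every small $\eta>0$ there is a $C^1$ function $P$, smooth on each side of $z=0$, satisfying*

1. *$0<P\le\eta\rho$ everywhere, and $P=\eta\rho$ for $z\le0$;*
2. *$P(0,y)\le C\eta e^{-\beta y}$ for $y\ge-1$;*
3. *$\mathcal LP+2P^2\le-c\eta\rho\,\mathbf 1_{\{z\le1\}}$ for $z>0$.*

*One can arrange either of the following.*

- **(I)** *$\rho=1$ and $m=m_\beta+O(1)$.*
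- **(II)** *Provided $\beta>2$: $m(t)=2t-1$, and $\rho\le1$ is decreasing with $\rho(t)\asymp(1+t)^{-3/2}$.*

*Proof.* It suffices to define $P$ for $z\ge0$, with $P=\eta\rho$ and $P_z=0$ at $z=0$.

Suppose first that $\beta<2$. Take $m=q(\beta)t-1$ and $\rho=1$. Fix $\beta'$ with $\beta<\beta'<\min(2\beta,4/\beta)$, and put
$$P=\eta\,\frac{\beta'e^{-\beta z}-\beta e^{-\beta'z}}{\beta'-\beta}.$$
We have $\mathcal Le^{-\alpha z}=\frac12(\alpha-\beta)(\frac4\beta-\alpha)e^{-\alpha z}$, so $\mathcal LP=-c\eta e^{-\beta'z}$. Since $P^2\le C\eta^2e^{-\beta'z}$, the claims follow for small $\eta$.

Now let $\beta\ge2$. Write $\tau=t+t_0$, where $t_0$ is a large absolute constant, and set
$$\theta=\tfrac34,\quad \Phi=e^{-z^2/2\tau}\quad\text{if }\beta>2,\qquad\qquad\theta=\tfrac14,\quad \Phi=\int_0^1e^{-r^2z^2/2\tau}dr\quad\text{if }\beta=2 .$$
In both cases $\tau^{-2\theta}z\Phi$ solves the heat equation in $(\tau,z)$, and
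$$\Phi_\tau=\tfrac12\Phi_{zz}+\frac{\Phi_z}z+\frac{2\theta}\tau\Phi,\qquad0\le-\Phi_z\le\frac z\tau\Phi .$$
Let $g(z)=4z-1+\frac2{1+z}$. Then $g(0)=1$, $g'(0)=2$, and for $z\ge0$
$$1+z\le g\le \min(4+4z,e^{2z}),\qquad 0\le g'\le4,\qquad|g-zg'|\le1,\qquad g''=4(1+z)^{-3}.$$

Define
$$j(t)=\int_{t_0}^{t_0+t}(\theta\tau^{-1}+\tau^{-5/4})\,d\tau=\theta\log(1+t)+O(1).$$
In case (I) take $m=2t-1-j$ and $\rho=1$. In case (II) take $m=2t-1$ and $\rho=e^{-2j}$. With $d=2-m'$, both choices satisfy
$$0\le d\le\frac2\tau,\qquad2d-\frac{\rho'}\rho=\frac{2\theta}\tau+2\tau^{-5/4}.$$
Put $P=\eta\rho\,e^{-2z}g\Phi$. Property 1 is clear. Property 2 follows from the Gaussian decay of $\Phi$ if $\beta>2$, and from the boundedness of $g\Phi$ at $t=0$ if $\beta=2$. For property 3 we compute
$$\begin{aligned}\frac{e^{2z}\mathcal LP}{\eta\rho}&=\Big(\frac{\rho'}\rho+\frac{2\theta}\tau-2d\Big)g\Phi+(g-zg')\frac{\Phi_z}z+d\,(g'\Phi+g\Phi_z)-\tfrac12g''\Phi\\&\le\Big(-2\tau^{-5/4}(1+z)+\frac9\tau-\frac2{(1+z)^3}\Big)\Phi .\end{aligned}$$
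If $1+z\ge5\tau^{1/4}$, the first term absorbs $9/\tau$. Otherwise $(1+z)^{-3}\ge\tau^{-3/4}/125\ge9/\tau$, once $t_0$ is large. Hence
$$\mathcal LP\le-\eta\rho e^{-2z}(1+z)^{-3}\Phi .$$
Finally, $2P^2\le32\eta^2\rho e^{-4z}(1+z)^2\Phi$, which cancels at most half of this for small $\eta$. ∎

The second lemma adds the attraction. Fix a smooth function $\chi:\mathbb R\to[0,1]$ that vanishes on $(-\infty,0]$ and equals $1$ on $[1,\infty)$.

**Lemma 2.3.** *Fix $P$ as in Lemma 2.2. There are $c_0,\varepsilon_0\in(0,\frac12]$ with the following property. Let $L\ge0$ be a smooth solution of $\mathcal LL=0$ on $\{z\ge0\}$. Let $\Lambda$ be a continuous function on $[0,T]$ such that*
$$\sup_{z\ge0}L+\sup_{0\le z\le1}|L_y|\le\Lambda(t)\le c_0\rho(t),\qquad\int_0^T\Lambda\,dt\le\tfrac18 .\tag{2.9}$$
*Let $\varepsilon\in[0,\varepsilon_0]$ in case (I), and $\varepsilon=0$ in case (II). Then there is a subsolution $U$ with*
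$$U(0,y)=-\log\big(1-P(0,y)+\chi(y+1)L(0,y)\big)+\varepsilon(y+1)_-^2,\qquad U(T,y)\ge\varepsilon\big(m(T)-y\big)_+^2-1 .$$

*Proof.* Let $J=(1+8\int_0^t\Lambda)\,\chi(z)L$. Then $0\le J\le2\chi L\le2\Lambda\le1$. Since $\mathcal L(\chi L)=-m'\chi'L-\frac12\chi''L-\chi'L_y$, we get
$$\mathcal LJ\ge8\Lambda\chi L-C\Lambda\mathbf 1_{\{z\le1\}}\ge2J^2-C\Lambda\mathbf 1_{\{z\le1\}}.$$
Put $p=P-J$, so that $p^2\le P^2+J^2$. For $z>0$ and small $c_0$,
$$\mathcal Lp+2p^2\le(C\Lambda-c\eta\rho)\mathbf 1_{\{z\le1\}}\le0 .$$
By (2.8), the $C^1$ function $U=-\log(1-p)+\varepsilon z_-^2$ satisfies (2.7) for $z>0$.

For $z<0$ we have $p=\eta\rho(t)$, which is non-increasing in $t$. So the left side of (2.7) is at most $2\varepsilon m'|z|\le\varepsilon z^2+\varepsilon(m')^2$, while the right side is at least $2\eta\rho+\varepsilon z^2$. Thus (2.7) holds there too if $\varepsilon_0$ is small. The bound at time $T$ follows from $-\log(1-p)\ge-J\ge-1$. ∎

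## 3 Small deviations of exponential sums

In this section and the next we write $n=N^2e^{-2T}$ for the number of cells of side $e^T$. We also set $\beta_T=2-T^{-1/2}$.

**Theorem 3.1.** *Let $\beta>0$.*

*(i) For every $D>0$ there is $v>0$ such that, for all $T\ge1$ and large $N$,*
$$\mathfrak m\big(|\bar\varphi|\le1,\ S_\beta(\varphi)\le ne^{\beta(m_\beta(T)-v)}\big)\le e^{-Dn}.$$

*(ii) There is $M>0$ such that, for all $T\ge1$ and large $N$, there is a set $G\subset\{|\bar\varphi|\le1\}$ with $\mathfrak m(G)\ge e^{-Mn}$ on which*
$$\max_x|\varphi_x|\le m_\beta(T)+M,\qquad S_\beta\le ne^{\beta(m_\beta(T)+M)},\qquad S_{\beta_T}\le ne^{\beta_T(m_2(T)+M)}.$$

For $\beta<2$ this is a lattice counterpart of the small deviations theorem of [BOW24]. The bound on $S_{\beta_T}$ is needed only for Theorem 1.4.

### 3.1 Upper bound

*Proof of Theorem 3.1 (i).* Apply Lemma 2.3 in case (I) with $L=0$. Choose $\eta$, and then $\varepsilon>0$, so small that $U(0,y)\le Ke^{-\beta y}$ for all $y\in\mathbb R$.

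Let $F(\varphi)=\exp(-S_\beta(\varphi+m_\beta(T)-v))$. For $\bar w\le2$, Proposition 2.1 and Jensen's inequality for the spatial average give
$$\log\mathbb EF(w+X_T)\le Cn-ce^{-2T}\sum_x\big(m(T)-m_\beta(T)+v-w_x\big)_+^2\le\big(C-c(v-C)_+^2\big)n .$$
On the set to be estimated we have $F\ge e^{-n}$. The claim follows from (2.3) on taking $v$ large. ∎

### 3.2 Lower bound

As in [BOW24], we damp the low Fourier modes. We need the following estimate for a single cell, which is proved at the end of the section.

**Lemma 3.2.** *Let $B$ be a square of side $2^j$, where $j=\lfloor T/\log2\rfloor$. There is $M'$, independent of $T$, such that for large $N$ the field $X_T$ belongs to each of the sets*
$$\Big\{\sum_{x\in B}e^{\beta|\varphi_x|}\le e^{\beta(m_\beta(T)+M')}\Big\},\qquad\Big\{\sum_{x\in B}e^{\beta_T|\varphi_x|}\le e^{\beta_T(m_2(T)+M')}\Big\}$$
*with probability at least $\frac12$.*

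*Proof of Theorem 3.1 (ii).* Cover $\mathbb T_N$ by at most $Cn$ such squares. Let $G$ be the intersection of $\{|\bar\varphi|\le1\}$ with all the corresponding sets. For large $M$, the three required bounds hold on $G$.

All these sets are closed, convex and symmetric. Royen's Gaussian correlation inequality [Roy14] states that any two such sets are positively correlated under a centred Gaussian measure. By induction, $\mathbb P(X_T\in G)\ge e^{-Cn}$.

For $k\ne0$, the $k$-th mode of $X_T$ has variance $1-e^{-s\lambda(k)}$ times that of $X$, where $s=s(T)\asymp e^{2T}$. The spatial mean of $X_T$ has density at most $CN$. So the density of the law of $X_T$ with respect to $\mathfrak m$ is at most
$$CN\prod_{k\ne0}\big(1-e^{-s\lambda(k)}\big)^{-1/2}\le CN\exp\Big(CN^2\int_{\mathbb R^2}\big|\log(1-e^{-cs|k|^2})\big|\,dk\Big)\le e^{Cn}.$$
Therefore $\mathfrak m(G)\ge e^{-Cn}$. ∎

*Proof of Lemma 3.2.* By the symmetry of $X_T$, it suffices to prove tightness of
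$$e^{-\beta m_\beta(T)}\sum_{B}e^{\beta X_T}\qquad\text{and}\qquad e^{-\beta_Tm_2(T)}\sum_Be^{\beta_TX_T},\tag{3.1}$$
uniformly in $T\ge1$ and large $N$. For $\beta<2$ the first variable has mean at most $1$.

For the other cases, let $\Xi$ be the branching random walk on $B$ that gives each proper dyadic subsquare an independent $\mathcal N(0,\log2)$ increment. The walk $\mathcal V=4j\log2-2\Xi$ is in the boundary case: over one generation, $\mathbb E\sum e^{-\mathcal V}=1$ and $\mathbb E\sum\mathcal Ve^{-\mathcal V}=0$. Put $W_j(r)=\sum_Be^{-r\mathcal V}$. For such a walk, the following sequences converge in law as $j\to\infty$:

- $j^{1/2}W_j(1)$, by [AS14];
- $j^{1/2}W_j(r_j)$, whenever $\sqrt j\,(1-r_j)$ has a finite positive limit, by [Mad16, Pai18];
- $j^{3r/2}W_j(r)$ for fixed $r>1$, by [Mad17].

Since $\sum_Be^{\alpha\Xi}=2^{2\alpha j}W_j(\alpha/2)$, the variables (3.1) are tight when $X_T$ is replaced by $\Xi$.

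The covariance of $\Xi$ is at most $j\log2-\log(1+|x-y|_\infty)$. By (2.2), it is bounded pointwise by the covariance of $X'=X_T+C\mathcal N$, where $\mathcal N$ is an independent standard Gaussian. Kahane's convexity inequality [Kah85] gives, for $u,\alpha>0$,
$$\mathbb E\exp\Big(-u\sum_Be^{\alpha X'-\frac{\alpha^2}2\operatorname{Var}X'}\Big)\ge\mathbb E\exp\Big(-u\sum_Be^{\alpha\Xi-\frac{\alpha^2}2\operatorname{Var}\Xi}\Big).$$
The two variances differ by $O(1)$. Tightness therefore passes from $\Xi$ to $X'$, and then to $X_T$. ∎

## 4 Free energy bounds: proofs of Theorems 1.1 and 1.4

### 4.1 Upper bound

**Proposition 4.1.** *(i) Let $\gamma<2$. There is $C_0$ such that for small $a$, for $T=\log\xi-C_0$ and for all $w$,*
$$\log\mathbb Ee^{-\sum_xV_a(w_x+X_T(x))}\le\xi^{-2}\sum_x\Big(C-c\big(m_\beta(\log\xi)-w_x\big)_+^2\Big).$$

*(ii) In the setting of Theorem 1.4, let $\delta=\gamma-2$. There is $c>0$ such that if $a\min(1+T,\delta^{-2})\le c$, then for all $w$,*
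$$\log\mathbb Ee^{-\sum_xV_a(w_x+X_T(x))}\le n/K .$$

*Proof.* In both parts we may assume $Ka\le1$. For $y\ge0$ we then have
$$e^{-KV_a(y)}\le1-e^{-Kb}Kb\,e^{-\beta y}+2Ka\,e^{-\gamma y}.$$
Fix $\eta$ so small that $P(0,y)\le e^{-Kb}Kb\,e^{-\beta y}$ for $y\ge0$. Suppose that $L$ satisfies the assumptions of Lemma 2.3 and
$$L(0,y)\ge2Ka\,e^{-\gamma y}\qquad(y\ge0).\tag{4.1}$$
Then the resulting subsolution has $U(0,\cdot)\le KV_a$ on all of $\mathbb R$, since $V_a=+\infty$ on the negative axis. Proposition 2.1 gives
$$\log\mathbb Ee^{-\sum_xV_a(w_x+X_T(x))}\le\frac{e^{-2T}}K\sum_x\Big(1-\varepsilon\big(m(T)-w_x\big)_+^2\Big).\tag{4.2}$$
It remains to choose $L$.

(i) Use case (I), with $\varepsilon=\varepsilon_0$ and
$$L=2Ka\,e^{\gamma(m_\gamma(t)-y)},\qquad\Lambda(t)=Ca\,e^{\gamma(m_\gamma(t)-m(t))}.$$
We have $\Lambda(\log\xi)\le C$ by (1.2), and $\Lambda'/\Lambda\ge\gamma(q(\gamma)-q(\beta\wedge2))>0$. So (2.9) holds for $T=\log\xi-C_0$ if $C_0$ is large. Since $m(T)=m_\beta(\log\xi)+O(1)$, the claim follows from (4.2).

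(ii) Use case (II). Let $u$ be the bounded solution of $u_t=\frac12u_{zz}$ with initial value
$$u_0(z)=\frac{\tanh z}{\cosh(\delta z)}.$$
It is odd in $z$, and non-negative for $z\ge0$. The function $L=Ca\,e^{-2z}u(t,z)$ solves $\mathcal LL=0$, and satisfies (4.1) for a suitable $C$.

The derivative $u_0'$ is bounded in $L^1\cap L^\infty$, so $\|u_z(t)\|_\infty\le C(1+t)^{-1/2}$. Writing $\mathsf p_t$ for the heat kernel on $\mathbb R$, oddness also gives
$$|u_z(t,z)|=\Big|\int_0^\infty\big(\mathsf p_t'(z-x)-\mathsf p_t'(z+x)\big)u_0(x)\,dx\Big|\le Ct^{-3/2}\int_0^\infty xu_0(x)\,dx\le C\delta^{-2}t^{-3/2}.$$
As $u\le z\|u_z\|_\infty$ for $z\ge0$, we may take
$$\Lambda(t)=Ca\min(1+t,\delta^{-2})\,(1+t)^{-3/2}.$$
Since $\rho\asymp(1+t)^{-3/2}$ is integrable, (2.9) holds when $a\min(1+T,\delta^{-2})$ is small. Now use (4.2) with $\varepsilon=0$. All constants are uniform on the compact set of parameters. ∎

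By (2.4), part (i) gives $f(a)\le C\xi^{-2}$ for $\gamma<2$. For $\gamma\ge2$, part (ii) gives $f(a)\le e^{-2T}/K$ for every admissible $T$. Taking $1+T=c/a$ yields the upper bound on $f$ in Theorem 1.4. If $a\le c\delta^2$, then every $T$ is admissible, and so $f(a)\le0$.

### 4.2 Lower bound

**Proposition 4.2.** *Let $T\ge1$, and let $f_*(a,h)=\liminf_NN^{-2}\log Z_N(a,h)$. Then*
$$f_*(a,h)\ge e^{-2T}\big(ca\,e^{\gamma(m_\gamma(T)-m_\beta(T))}-C\big)-ChT.\tag{4.3}$$
*In the setting of Theorem 1.4, if $\gamma-2\le T^{-1/2}$ or $T=1$, then with uniform constants*
$$f_*(a,h)\ge e^{-2T}(caT-C)-ChT.\tag{4.4}$$

*Proof.* Take $G$ and $M$ from Theorem 3.1 (ii), and put $H=m_\beta(T)+M$. Remove from $G$ the set in Theorem 3.1 (i), applied with exponent $\gamma$ and $D=M+1$. The remaining set $G'$ has measure at least $\frac12e^{-Mn}$, and so does its translate $G'+H$. On this translate,
$$0\le\varphi\le2H,\qquad S_\beta\le n,\qquad S_\gamma\ge cn\,e^{\gamma(m_\gamma(T)-m_\beta(T))}.$$
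Restricting the integral defining $Z_N$ to $G'+H$ proves (4.3).

For (4.4), construct $G$ with the smallest value of $\beta$ in the compact set. This suffices, because that value exceeds $2$ and $S_\alpha(\varphi)$ decreases in $\alpha$ when $\varphi\ge0$. This time remove the set in Theorem 3.1 (i) with exponent $2$. Since $m_2(T)-m_\beta(T)=\frac12\log(1+T)$, on $G'+H$ we have
$$S_2\ge cn(1+T),\qquad S_{\beta_T}\le n(1+T).$$
If $\gamma\le2+T^{-1/2}$, the Cauchy–Schwarz inequality gives
$$S_\gamma\ge S_{2+T^{-1/2}}\ge S_2^2/S_{\beta_T}\ge cnT .$$
If $T=1$, the bound $S_\gamma\ge cn$ follows directly from $\varphi\le2H$. In both cases we conclude as before. ∎

Letting $h\downarrow0$ and then $T\to\infty$ in (4.3) shows that $f\ge0$.

For $\gamma<2$, take $T=\log\xi+C_1$ with $C_1$ large. By (1.2), the bracket in (4.3) is then at least $1$. Hence there are $c_1,c_2>0$ such that
$$f_*(a,h)\ge2c_1\xi^{-2}\qquad\text{for }0<h\le c_2\,\xi^{-2}/\log\xi .\tag{4.5}$$
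Together with Section 4.1, this proves $f\asymp\xi^{-2}$. For $\beta=2\gamma$ the explicit asymptotics follow from (1.2), because
$$\gamma\big(m_\gamma(t)-m_{2\gamma}(t)\big)=\begin{cases}(1-\frac{\gamma^2}2)\,t,&\gamma<1,\\ \frac12t+\frac14\log(1+t),&\gamma=1,\\ \frac12(2-\gamma)^2t+\frac{3\gamma}4\log(1+t),&1<\gamma<2.\end{cases}$$
This completes the proof of Theorem 1.1.

For $\gamma\ge2$, Section 4.1 and $f\ge0$ give $a_c\ge c(\gamma-2)^2$. For small $a$, take $T=C_2/a$ in (4.4) with $C_2$ large. This is allowed if $a\ge C_2(\gamma-2)^2$, and it gives $f(a)\ge e^{-2C_2/a}$. Since $f$ is non-decreasing, it follows that $a_c\le C_2(\gamma-2)^2$ for $\gamma$ close to $2$. For the remaining $\gamma$, (4.4) with $T=1$ gives $a_c\le C$. This completes the proof of Theorem 1.4.

## 5 Height and correlations: proof of Theorem 1.2

Let $\gamma<2$, let $a$ be small, and let $h$ be as in (4.5). In this section we write
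$$n=N^2\xi^{-2},\qquad H=m_\beta(\log\xi),\qquad\psi=e^{\xi^2\Delta}\varphi .$$
For large $N$ we have $Z_N(a,h)\ge e^{c_1n}\ge1$.

The potential $2V_a$ has parameters $(2a,2b)$, and $\xi(2a)\asymp\xi(a)$. So Proposition 4.1 (i) provides $T=\log\xi+O(1)$ such that, for all $w$,
$$\mathbb Ee^{-2\sum_xV_a(w_x+X_T(x))}\le\exp\Big(Cn-c\,\xi^{-2}\sum_x(H-w_x)_+^2\Big).\tag{5.1}$$

Let $\sigma(k)=\sum_xe^{ik\cdot x}(\langle\varphi_0\varphi_x\rangle-\langle\varphi_0\rangle^2)\ge0$ be the structure factor. For $k\neq0$ put $r(k)=\sigma(k)\lambda(k)/2\pi$. By (2.5), $r(k)\le1$. We deduce the theorem from two estimates, which are proved below.

**Lemma 5.1.** $\langle(\psi_0-H)^2\rangle\le C$.

**Lemma 5.2.** $\sum_{k\ne0}(1-r(k))^2\le Cn$.

*Proof of Theorem 1.2.* By translation invariance and Lemma 5.1, $\langle\varphi_0\rangle=\langle\psi_0\rangle=H+O(1)$. The variance of $\psi_0$ is $N^{-2}\sum_ke^{-2\xi^2\lambda(k)}\sigma(k)$, so Lemma 5.1 also gives
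$$N^{-2}\sum_{|k|\le1/\xi}\sigma(k)\le C .$$
By Lemma 5.2 and the Cauchy–Schwarz inequality,
$$N^{-2}\sum_{|k|>1/\xi}\Big|\sigma(k)-\frac{2\pi}{\lambda(k)}\Big|\le\frac C\xi\Big(N^{-2}\sum_{|k|>1/\xi}\lambda(k)^{-2}\Big)^{1/2}\le C .$$
Both bounds also hold with $2\pi/(\lambda(k)+\xi^{-2})$ in place of $\sigma(k)$. Therefore
$$N^{-2}\sum_k\Big|\sigma(k)-\frac{2\pi}{\lambda(k)+\xi^{-2}}\Big|\le C .$$
By Fourier inversion, the covariance is within $C$ of the massive Green function $2\pi(\xi^{-2}-\Delta)^{-1}(0,x)$. For $N\ge\xi$, the latter equals $\log_+(\xi/(1+|x|))+O(1)$. ∎

### 5.1 Estimates

*Proof of Lemma 5.1.* We first bound the downward deviations. Write $\varphi=w+X_T$. Since $e^{\xi^2\Delta}$ is doubly stochastic, Jensen's inequality gives
$$\sum_x(H-\psi_x)_+^2\le2\sum_x(H-w_x)_+^2+2\|e^{\xi^2\Delta}X_T\|_2^2 .$$
The covariance of $e^{\xi^2\Delta}X_T$ has norm at most $2\pi s(T)\le C\xi^2$. Its trace is at most $C\xi^2N^2p_{2\xi^2}\le CN^2$. For a small constant $\varepsilon>0$ it follows that
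$$\mathbb E\exp\big(4\varepsilon\xi^{-2}\|e^{\xi^2\Delta}X_T\|_2^2\big)\le e^{Cn}.$$
We combine this with (5.1) by the Cauchy–Schwarz inequality, and then use (2.4) and $Z_N\ge1$. This yields
$$\Big\langle\exp\Big(\varepsilon\xi^{-2}\sum_x(H-\psi_x)_+^2\Big)\Big\rangle\le e^{Cn}.$$
Jensen's inequality and translation invariance now give $\langle(H-\psi_0)_+^2\rangle\le C$.

For the upward deviations, let $1\le v\le n$, and let $B\ni0$ be a square of side $\lfloor\sqrt v\,\xi\rfloor$. Since $Z_N(0,h)\le(hN^2)^{-1}\le1$, the chessboard estimate (2.6) gives
$$\Big\langle\exp\Big(-a\sum_{x\in B}e^{-\gamma\varphi_x}\Big)\Big\rangle\le\Big(\frac{Z_N(0,h)}{Z_N(a,h)}\Big)^{|B|/N^2}\le e^{-cv}.$$
Thus $a\sum_Be^{-\gamma\varphi_x}\ge1$ outside an event of probability at most $e^{1-cv}$. If this inequality holds and $\psi_0\ge H+v$, then by (1.2),
$$\sum_{x\in B}e^{-\gamma(\varphi_x-\psi_0)}\ge a^{-1}e^{\gamma(H+v)}=\xi^{2+\gamma^2/2}e^{\gamma v}.\tag{5.2}$$

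For $x\in B$, the variance of $X(x)-(e^{\xi^2\Delta}X)(0)$ is
$$\frac{2\pi}{N^2}\sum_{k\ne0}\frac{|e^{ik\cdot x}-e^{-\xi^2\lambda(k)}|^2}{\lambda(k)}\le\log\xi+C\log v+C .$$
Here we bounded the numerator by $1+3e^{-\xi^2\lambda(k)}$ for $|k|>1/\xi$, and by $C\min(1,v\xi^2|k|^2)$ otherwise. By (2.5), the left side of (5.2) therefore has mean at most $Cv^C\xi^{2+\gamma^2/2}$. Markov's inequality gives
$$\langle\mathbf 1_{\{\psi_0\ge H+v\}}\rangle\le Ce^{-cv}\qquad(1\le v\le n).\tag{5.3}$$

It remains to treat the event $\psi_0>H+n$. For large $N$,
$$\langle e^{hN^2\bar\varphi/2}\rangle=Z_N(a,h/2)/Z_N(a,h)\le e^{N^2},$$
so $\langle\bar\varphi^4\rangle\le Ch^{-4}$. By (2.5), also $\langle(\psi_0-\bar\varphi)^4\rangle\le C(\log N)^2$. By (5.3) with $v=n$ and the Cauchy–Schwarz inequality, this event contributes $o(1)$ to $\langle(\psi_0-H)_+^2\rangle$ as $N\to\infty$. Integrating (5.3) finishes the proof. ∎

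*Proof of Lemma 5.2.* The law of $\varphi-\bar\varphi$ has density
$$\mathcal D(X)=\frac1{Z_N(a,h)}\int_0^\infty e^{-hN^2\zeta}\,e^{-\sum_xV_a(\zeta+X(x))}\,d\zeta$$
with respect to the law of $X$. The Cauchy–Schwarz inequality in $\zeta$, together with (2.4) and (5.1), gives $\mathbb E\mathcal D^2\le e^{Cn}$. So the relative entropy satisfies
$$\mathbb E[\mathcal D\log\mathcal D]\le\log\mathbb E\mathcal D^2\le Cn .$$

Let $\hat\varphi_k=N^{-1}\sum_xe^{-ik\cdot x}\varphi_x$ and $t_k=1-r(k)\in[0,1]$, and set
$$F(\varphi)=\frac1{4\pi}\sum_{k\ne0}t_k\lambda(k)|\hat\varphi_k|^2 .$$
The Donsker–Varadhan inequality gives
$$\mathbb E[\mathcal D\log\mathcal D]\ge-\langle F\rangle-\log\mathbb Ee^{-F(X)}=\frac12\sum_{k\ne0}\big(\log(1+t_k)-t_kr(k)\big)\ge\frac14\sum_{k\ne0}t_k^2,$$
where we used $\log(1+t)\ge t-t^2/2$. The lemma follows. ∎
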